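\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\D}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ep}{\varepsilon}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Bb}{\mathcal{B}}
\newcommand{\Gg}{\mathcal{G}}
\newcommand{\Ii}{\mathcal{I}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Zz}{\mathcal{Z}}
\newcommand{\cl}{\mathfrak{c}}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
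\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{asM}{Assumption (Moments)}
\newtheorem*{asH}{Assumption (H\"older)}
\numberwithin{equation}{section}
\newcommand{\step}[1]{\smallskip\noindent\emph{\underline{#1}}}

\title[Pointwise bulk universality]{A sharp regularity criterion for pointwise bulk universality of Wigner matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Tao and Vu asked for which entry distributions the rescaled eigenvalue correlation functions of a Wigner matrix converge locally uniformly in the bulk. For real symmetric and complex Hermitian matrices with finite moments, we prove that it suffices for the distribution function of the off-diagonal entries to be H\"older continuous of some positive order. No density is required, so the Cantor distribution is covered. The convergence holds for correlations of every order, uniformly in the energy and at a polynomial rate. The condition is also necessary for real symmetric matrices with identically distributed entries, and in both symmetry classes when the entries are bounded and the diagonal law is a dilation of the off-diagonal one. The proof shows that resolvent observables are almost unchanged when a fixed block of the matrix is averaged against a smooth signed kernel. This rests on a counting argument based on Bourgain's sum-product estimate.
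\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Wigner--Dyson--Mehta conjecture states that the local eigenvalue statistics of a large random matrix depend only on its symmetry class. Let $H$ be an $N\times N$ real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$) Wigner matrix, and let $\varrho(E)=\frac1{2\pi}\sqrt{4-E^2}$ be the semicircle density. The rescaled $k$-point correlation measure at an energy $E\in(-2,2)$ is defined by
\begin{equation}\label{eq:rho}
\int_{\RR^k}f\,\D\rho^{(k)}_{N,E}
=\EE\sum_{j_1,\dots,j_k\text{ distinct}}f\Big(\big(N\varrho(E)(\lambda_{j_l}(H)-E)\big)_{l\le k}\Big).
\end{equation}
For the Gaussian ensembles it has a density, which converges to a bounded Lipschitz function~$\Upsilon_k$. The limit is the sine-kernel determinant if $\beta=2$ and the corresponding Pfaffian if $\beta=1$, and $\Upsilon_1=1$; see~\cite{Mehta}.

For general Wigner matrices, convergence to $\Upsilon_k$ is known against continuous test functions. Tao and Vu~\cite{TV} posed the problem of determining the entry distributions for which it holds in stronger senses. The strongest on their list is locally uniform convergence of the densities.

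\subsection{Goals}
We seek the laws of the entries for which $\rho^{(k)}_{N,E}$ has a density and
\begin{equation}\label{eq:goal}
\lim_{N\to\infty}\ \sup_{|E|\le2-\kappa}\ \sup_{s\in[-L,L]^k}\big|\rho^{(k)}_{N,E}(s)-\Upsilon_k(s)\big|=0
\qquad\text{for all }k\ge1,\ L>0,\ \kappa\in(0,2).
\end{equation}
Two features separate this question from the usual form of universality.
\begin{description}
\item[Scales] For fixed $N$, a density involves all resolutions at once. An exceptional event cannot be discarded merely because its probability is $N^{-D}$, or even $e^{-cN}$.
\item[Regularity] The eigenvalues are nonlinear functions of the entries and may have a much smoother law. A sharp criterion must therefore allow for singular entries.
\end{description}

\subsection{Contributions}
Let $\mu$ be the law from which the off-diagonal entries are built, and assume that all moments are finite. We call $\mu$ \emph{H\"older} if there are $C>0$ and $\alpha\in(0,1]$ such that
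\begin{equation}\label{eq:holder}
\mu([x-t,x+t])\le Ct^\alpha\qquad\text{for all }x\in\RR,\ t>0.
\end{equation}
Our main result, Theorem~\ref{th:main}, identifies this as the relevant condition.\smallskip

\textbf{(Sufficiency)} If $\mu$ is H\"older, then \eqref{eq:goal} holds in both symmetry classes, with an error $O(N^{-c})$. No regularity is asked of the diagonal. Condition~\eqref{eq:holder} covers all densities in $L^p$ with $p>1$, the Cantor distribution and all Bernoulli convolutions. Every convolution power of the Cantor distribution is singular, so the eigenvalues satisfy a local limit theorem in cases where sums of the entries do not.\smallskip

\textbf{(Necessity)} For real symmetric matrices whose entries on and above the diagonal are identically distributed, \eqref{eq:goal} holds \emph{if and only if} $\mu$ is H\"older. The same equivalence holds in both classes if $\mu$ has compact support and the diagonal law is a dilation of $\mu$.\smallskip

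\textbf{(Block averaging)} The main tool is Proposition~\ref{prop:block}. For observables of resolution $\eta$, in units of the eigenvalue spacing, one may add to a fixed block of $H$ a matrix drawn from a smooth signed kernel. The width of the kernel is a small power of $\eta$, and the error is an arbitrarily large power of $\eta$. Such a perturbation can be far larger than an entry of $H$. It is absorbed by the rows that meet the block, through their Schur complement. After this averaging, the regularity of the spectrum follows from finite-dimensional perturbation theory.\smallskip

\textbf{(Non-resonance)} Block averaging requires the characteristic function of a row to be small at certain vectors built from resolvents, although $\widehat\mu$ need not vanish at infinity. Theorem~\ref{th:nonres} proves this at all scales by a union bound. Bourgain's sum-product estimate supplies the gain that makes the union bound converge.

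\subsection{Relevant literature}
Johansson~\cite{Joh} proved bulk universality for Hermitian matrices with a Gaussian component, and Erd\H{o}s, P\'ech\'e, Ram\'irez, Schlein and Yau~\cite{EPRSY} treated smooth densities. Convergence against continuous test functions at a fixed energy, without smoothness, is proved in~\cite{TV} for $\beta=2$ and in~\cite{BEYY} for $\beta=1$. We use a quantitative version~\cite{AEK,EKS}, which rests on~\cite{LSY}.

Fewer results concern densities. Tao and Vu~\cite{TV} extracted local $L^1$ convergence from~\cite{EPRSY}, assuming a number of derivatives that depends on $k$. The closest published result to ours is that of Maltsev and Schlein~\cite{MS}, who obtained locally uniform convergence for $k=1$, $\beta=2$ and sufficiently regular densities. Table~\ref{tab} compares these statements.

\begin{table}[ht]
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|l|l|l|l|l|}
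\hline
\textbf{Result}&\textbf{Class}&\textbf{Entries}&\textbf{Order}&\textbf{Convergence}\\ \hline
\cite{TV,BEYY}&$\beta=1,2$&no regularity&all $k$&vague\\ \hline
\cite{EPRSY,TV}&$\beta=2$&smooth density&all $k$&local $L^1$\\ \hline
\cite{MS}&$\beta=2$&smooth density&$k=1$&locally uniform\\ \hline
Theorem~\ref{th:main}&$\beta=1,2$&condition \eqref{eq:holder}&all $k$&locally uniform\\ \hline
\end{tabular}
\smallskip
\caption{Modes of bulk universality at a fixed energy.}\label{tab}
\end{table}

Scales below the eigenvalue spacing also appear in Wegner estimates~\cite{ESY}, in the study of the smallest gaps~\cite{Bourgade,NTV}, and in bounds on the least singular value of symmetric matrices~\cite{Ver,CJMS}. For matrices without symmetry, sharp estimates on the least singular value are available down to exponentially small scales~\cite{SSS,HC,Gong}. Bourgain~\cite{BouDOS} showed that the one-dimensional Anderson model has a smooth density of states when the site law has compact support and positive dimension. This is a precedent for the regularisation found here.

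Several of our techniques are borrowed. The decoupling of quadratic forms is as in~\cite{CTV,Ver}. Balancing the size of a net against a small-ball probability is the method of~\cite{RVLO,Ver,CJMS}, and the greedy selection of coordinates comes from inverse Littlewood--Offord theory~\cite{TVLO}. Our signed kernel plays a role similar to the reverse heat flow of~\cite{EPRSY}. The proof of Lemma~\ref{lem:crowd} adapts an argument from~\cite{ESY,NTV}.

\subsection{Open questions}
We do not classify all pairs of diagonal and off-diagonal laws. In particular, a regular diagonal might compensate for an off-diagonal law that is not H\"older. We also do not treat the spectral edge, where a fixed block has much less influence on the eigenvalues. Finally, our exponent $c$ is not explicit.

\subsection{Outline}
Section~\ref{sec:setup} lists the assumptions, the quoted results and some elementary estimates. Non-resonance is proved in Section~\ref{sec:nonres} and block averaging in Section~\ref{sec:block}. The main theorem and its proof occupy Section~\ref{sec:main}. Appendix~\ref{app} contains the remaining proofs.

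\section{Setup and preliminary results}\label{sec:setup}

\subsection{Notations}
We write $|\cdot|$ for the Euclidean and Frobenius norms and $\|\cdot\|$ for the operator norm. For a polynomial $P$, $\|P\|$ is the sum of the moduli of its coefficients. Set $\FF=\RR$ if $\beta=1$ and $\FF=\CC$ if $\beta=2$.

Fix $\kappa\in(0,2)$ and $c_0>0$; the latter is chosen in Section~\ref{sec:proofA}. Throughout,
\[
|E|\le2-\kappa,\qquad 0<\eta\le N^{-c_0},\qquad N\ge N_0.
\]
The constants $C,c,N_0$ may depend on the laws of the entries and on all parameters declared fixed, but never on $E$ or $\eta$. There is no lower bound on $\eta$.

An event holds \emph{with overwhelming probability} (w.o.p.) if, for every fixed $D$, its complement has probability at most $\eta^D$ for $N\ge N_0(D)$. We write $U\prec U'$ if $U\le\eta^{-\ep}U'$ w.o.p.\ for every fixed $\ep>0$. Since $N\le\eta^{-1/c_0}$, union bounds over polynomially many indices are harmless.

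\subsection{Wigner matrices}
Let $\xi,\xi'$ be independent with law $\mu$. Put $\zeta=\xi$ if $\beta=1$ and $\zeta=(\xi+\ii\xi')/\sqrt2$ if $\beta=2$. The matrix $H=N^{-1/2}(\zeta_{ij})$ is self-adjoint, and its entries on and above the diagonal are independent. The $\zeta_{ij}$ with $i<j$ are distributed as $\zeta$, and the $\zeta_{ii}$ have law $\nu$.

\begin{asM}
The laws $\mu$ and $\nu$ are centred, do not depend on $N$ and have finite moments of all orders. The variance of $\mu$ is one and that of $\nu$ is positive.
\end{asM}
\begin{asH}
The law $\mu$ satisfies \eqref{eq:holder}.
\end{asH}

Both are in force unless stated otherwise. We work with the rescaled matrix $M:=N(H-E)$. Given a set $I$ of a fixed number $r$ of indices, we decompose it as
\begin{equation}\label{eq:blocks}
M=\begin{pmatrix}M_{II}&\sqrt N X^*\\ \sqrt N X&Y\end{pmatrix}.
\end{equation}
The $r$ columns of $X$ are independent of each other, of $M_{II}$ and of the minor $Y$. Their coordinates are independent and distributed as $\zeta$ or $\bar\zeta$. We call such vectors \emph{entry vectors}.

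\subsection{Quoted results}
We use the following four theorems.

\smallskip
\textbf{(Q1) Local law} \cite{EYY,BK}. For $\ep\in(0,1)$, $D>0$ and $N$ large, the following hold with probability at least $1-N^{-D}$. We have $\|H\|\le3$, every unit eigenvector satisfies $\|u\|_\infty\le N^{\ep-1/2}$, and every interval of length $N^{\ep-1}$ in $[-2+\kappa/2,2-\kappa/2]$ contains at least $cN^\ep$ eigenvalues.

\smallskip
\textbf{(Q2) Vague universality with a rate} (\cite{AEK}, \cite[Corollary 2.6]{EKS}). For each $f\in C_c^\infty(\RR^k)$ there are $C,c>0$ such that, for all $|E|\le2-\kappa$,
\[
\Delta_{N,E}(f):=\Big|\int f\,\D\rho^{(k)}_{N,E}-\int f\,\Upsilon_k\Big|\le CN^{-c}.
\]
These papers treat more general matrices. Their normalisations differ from ours by factors $1+O(1/N)$, which do not affect the statement.

\smallskip
\textbf{(Q3) Small balls for projections} \cite[Corollary 1.4]{RV}. Suppose that a random vector has independent real coordinates, each giving mass at most $\mathsf p$ to every interval of radius $t$. Then its orthogonal projection onto an $n$-dimensional subspace gives mass at most $(C\mathsf p)^n$ to every ball of radius $t\sqrt n$, where $C$ is absolute.

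\smallskip
\textbf{(Q4) Multiplicative convolutions} (\cite{Bou}, in the form of \cite[Proposition 3.2]{BD}). For every $a>0$ there are $m\ge1$ and $a'>0$ with the following property. If $\mu_1,\dots,\mu_m$ are Borel measures on $[1,2]$ with $\mu_i([x-t,x+t])\le C't^a$ for all $x$ and $t$, then
\[
\Big|\int e^{\ii ux_1\cdots x_m}\,\mu_1(\D x_1)\cdots\mu_m(\D x_m)\Big|\le C(a,C')|u|^{-a'},\qquad|u|\ge1.
\]

We also use Esseen's inequality: for a random vector $S\in\RR^d$ and $R>0$,
\begin{equation}\label{eq:esseen}
\sup_y\PP(|S-y|\le1/R)\le C_dR^{-d}\int_{|\omega|\le R}|\EE e^{\ii S\cdot\omega}|\,\D\omega.
\end{equation}

\subsection{First consequences}
Let $x$ be an entry vector, or the difference of two independent copies of one. By (Q3), applied to real and imaginary parts, every orthogonal projection $\Pi$ of rank at least $n$ satisfies
\begin{equation}\label{eq:sb}
\PP(|\Pi x|\le t)\le(Ct^\alpha)^n.
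\end{equation}
Next, with $u$ ranging over the unit eigenvectors of $H$,
\begin{equation}\label{eq:basic}
\max_{i,j}|\zeta_{ij}|\prec1,\qquad\|H\|\prec1,\qquad\sqrt N\max_u\|u\|_\infty\prec1.
\end{equation}
Moreover, for fixed $\ep$ and $n$,
\begin{equation}\label{eq:window}
M\text{ has at least $n$ eigenvalues in }[-\eta^{-\ep},\eta^{-\ep}]\quad\text{w.o.p.}
\end{equation}
Indeed, the first bound in \eqref{eq:basic} is Markov's inequality. The other claims follow from (Q1) when $\eta^{-\ep}\le N^4$. When $\eta^{-\ep}>N^4$ they follow from $\|u\|_\infty\le1$ and $\|H\|\le\sqrt N\max|\zeta_{ij}|$. The same statements hold for the minors in \eqref{eq:blocks}.

For $t\in\FF$ and a vector $v$, define
\[
\phi(t):=|\EE e^{\ii\re(\zeta t)}|=\big|\widehat\mu(\re t/\sqrt\beta)\,\widehat\mu(\im t/\sqrt\beta)\big|,
\qquad\Phi(v):=\prod_j\phi(v_j).
\]
The function $\phi$ is Lipschitz, and it is unchanged if $\zeta$ is replaced by $\bar\zeta$. Let $\tilde\xi:=(\xi-\xi')/\sqrt\beta$. Its law is symmetric and H\"older, and
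\begin{equation}\label{eq:phisq}
\phi(t)^2\le\EE e^{\ii\tilde\xi\re t}.
\end{equation}
The next three lemmas are proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:char}\
\begin{enumerate}
\item[1)] For all $t\in\FF$, $\phi(t)\le\exp\big(-c|t|^2(1+|t|)^{-4/\alpha}\big)$.
\item[2)] There are $m\ge1$ and $\tau_0\in(0,1]$ such that the product $\xi^\times$ of $m$ independent copies of $\tilde\xi$ satisfies $|\EE e^{\ii u\xi^\times}|\le C(1+|u|)^{-\tau_0}$ for all $u\in\RR$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:crowd}
Fix $\ep,D>0$ and let $\delta=\eta^\ep$. There is $n$ such that, with probability at least $1-\eta^D$, every interval of length $\delta$ contains at most $n$ eigenvalues of $M$. The same holds for $Y$, with $n$ independent of $r$.
\end{lemma}

\begin{lemma}\label{lem:mass}
Fix $\ep,D,L,C_*>0$ and let $\delta=\eta^\ep$. There is $r_1$ such that, for every $|s|\le L$ and every set $I$ of $r_1$ indices, the following holds with probability at least $1-\eta^D$. Every unit vector $w\in\FF^N$ with $|(M-s)w|\le C_*\delta$ satisfies $\sqrt N|w_I|\ge\delta$.
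\end{lemma}

\section{Non-resonance of resolvent vectors}\label{sec:nonres}

Fix $r,p\ge1$ and $L_0\ge1$, and let $Y$ be the minor in \eqref{eq:blocks}. Let $x$ be the difference of two independent copies of an entry vector, independent of $Y$. Let $Q$ be a monic real polynomial of degree $p$ whose roots satisfy $|z|\le L_0$ and $|\im z|\ge\eta$. For $P\in\FF[y]$ of degree less than $p$, set
\[
v(P):=P(Y)Q(Y)^{-1}x.
\]
All estimates in this section are uniform in $Q$.

\begin{theorem}\label{th:nonres}
Fix $\ep,C_0,D>0$. If $\eta^{-\ep}\le\|P\|\le\eta^{-C_0}$, then $\EE\,\Phi(v(P))\le C\eta^D$.
\end{theorem}

The proof uses the following estimate, established in Appendix~\ref{app}, and the counting lemma of the next subsection.

\begin{lemma}\label{lem:vP}
Simultaneously for all $P$ of degree less than $p$, we have $\|P\|\prec|v(P)|$ and $\sqrt N\|v(P)\|_\infty\prec|v(P)|$.
\end{lemma}

\subsection{A counting lemma}
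Let $d=\beta p$. We identify row vectors $w\in\FF^p$ and column vectors $\omega\in\FF^p$ with elements of $\RR^d$, paired by $w\cdot\omega=\re(w\omega)$. Given $T,K\ge2$ and a finite, possibly empty, tuple of rows $\bw=(w_i)$, define
\[
\Ii(\bw):=\int_{\RR^d}\prod_i\phi(w_i\omega)^2\,e^{-|\omega|^2/(2T^2)}\,\D\omega,
\qquad W(\bw,K):=\{w:\ \Ii(\bw,w)\ge\Ii(\bw)/K\}.
\]
The quantity $T^{-d}\Ii(\bw)$ measures the concentration of $\sum_i\zeta_iw_i$ at scale $1/T$. Thus $W(\bw,K)$ consists of the rows whose addition hardly reduces this concentration.

\begin{lemma}\label{lem:count}
The following hold, with constants independent of $\bw$ and of its length.
\begin{enumerate}
\item[1)] The map $w\mapsto\Ii(\bw,w)/\Ii(\bw)$ is $CT$-Lipschitz, and $\vol W(\bw,K)\le K^C/\Ii(\bw)$.
\item[2)] For every $\gamma\in(0,1]$ there is $c_1\in(0,\gamma]$ such that the following holds for $T$ large. Suppose that $\Ii(\bw)\ge T^\gamma$ and that some $p$ rows of $\bw$ form a matrix with least singular value at least $T^{-\gamma/(4d)}$. Then
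\[
\vol W(\bw,T^{c_1})\le T^{-c_1}/\Ii(\bw).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\Ii=\Ii(\bw)$. The integrand defining $\Ii$ is the characteristic function of
\[
S=S'+G/T,\qquad S'=\sum_i(\zeta_i-\zeta_i')w_i,
\]
where the $\zeta_i,\zeta_i'$ are independent copies of $\zeta$ and $G$ is an independent standard Gaussian vector. Let $\mathsf m$ be the probability measure whose density is this integrand divided by $\Ii$, and put $g(w)=\int e^{\ii w\cdot\omega}\mathsf m(\D\omega)$. By Fourier inversion, $g$ is $(2\pi)^d/\Ii$ times the density of $S$. In particular,
\begin{equation}\label{eq:g}
0\le g\le1,\qquad\|g\|_2^2\le\int g=(2\pi)^d/\Ii.
\end{equation}

1) A Gaussian integration gives
\[
\int|\omega|^2\mathsf m(\D\omega)=\frac{\EE\big[(dT^2-T^4|S'|^2)e^{-T^2|S'|^2/2}\big]}{\EE e^{-T^2|S'|^2/2}}\le dT^2.
\]
Since $\Ii(\bw,w)/\Ii=\int\phi(w\omega)^2\mathsf m(\D\omega)$, the Lipschitz bound follows. By \eqref{eq:phisq}, this ratio is at most $\EE g(\tilde\xi w)$.

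Take $\sigma=cK^{-1/\alpha}$ with $c$ so small that $\PP(|\tilde\xi|\notin[\sigma,1/\sigma])\le1/(2K)$, and define
\[
\Aa f(w):=\EE\big[f(\tilde\xi w)\one_{\sigma\le|\tilde\xi|\le1/\sigma}\big].
\]
Then $\Aa g\ge1/(2K)$ on $W(\bw,K)$. As $\int\Aa g\le\sigma^{-d}\int g$, Markov's inequality gives the volume bound.

2) Let $K=T^{c_1}$ and suppose that $\vol W(\bw,K)>1/(K\Ii)$. Then $\|\Aa g\|_2^2\ge1/(4K^3\Ii)$. Both $\Aa$ and its adjoint are weighted averages of dilations, so $\Aa$ is a bounded normal operator on $L^2(\RR^d)$. Let $m$ be as in Lemma~\ref{lem:char}. The spectral theorem, Jensen's inequality and \eqref{eq:g} yield
\begin{equation}\label{eq:lower}
\|\Aa^mg\|_2^2=\langle(\Aa^*\Aa)^mg,g\rangle\ge\frac{\|\Aa g\|_2^{2m}}{\|g\|_2^{2m-2}}\ge\frac{cK^{-3m}}{\Ii}.
\end{equation}
On the other hand, the positivity of $g$ and Lemma~\ref{lem:char} give
\[
0\le\Aa^mg(w)\le\EE g(\xi^\times w)\le C\int(1+|w\cdot\omega|)^{-\tau_0}\mathsf m(\D\omega).
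\]
The operator $(\Aa^*)^m$ averages dilations by factors of modulus in $[\sigma^m,\sigma^{-m}]$, with total weight at most $\sigma^{-md}$. Hence
\begin{equation}\label{eq:upper}
\|\Aa^mg\|_2^2=\langle g,(\Aa^*)^m\Aa^mg\rangle\le\frac{C\sigma^{-m(d+1)}}{\Ii}\,\EE(1+|S\cdot\omega|)^{-\tau_0},
\end{equation}
where $\omega$ has law $\mathsf m$ and is independent of $S$.

The density of $\mathsf m$ is at most $1/\Ii\le T^{-\gamma}$, so $\PP(|\omega|\le T^{\gamma/(2d)})\le CT^{-\gamma/2}$. If $|\omega|>T^{\gamma/(2d)}$, the hypothesis on the singular value provides an index $i$ with $|w_i\omega|\ge cT^{\gamma/(4d)}$. Then $S\cdot\omega$ contains an independent summand $u\tilde\xi$ with $|u|\ge cT^{\gamma/(4d)}$. For such $\omega$, the H\"older property gives
\[
\PP\big(|S\cdot\omega|\le T^{\gamma/(8d)}\,\big|\,\omega\big)\le CT^{-\alpha\gamma/(8d)}.
\]
The expectation in \eqref{eq:upper} is therefore at most $CT^{-c_2}$, where $c_2=\min(\alpha,\tau_0)\gamma/(8d)$. Comparing \eqref{eq:lower} and \eqref{eq:upper}, we get $T^{c_2}\le CK^{3m+m(d+1)/\alpha}$. This is false if $c_1$ is small and $T$ is large.
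\end{proof}

\subsection{Proof of Theorem~\ref{th:nonres}}
Write $v=v(P)$. It suffices to prove that $\PP(\Phi(v)\ge\eta^D)\le C\eta^D$.

\step{Step 1: Small coordinates.}
We have $\sup_\RR|P/Q|\le C\|P\|\eta^{-p}$. Together with Lemma~\ref{lem:vP}, this gives a constant $C_1\ge\ep$ such that, w.o.p.,
\[
\eta^{-\ep/2}\le|v|\le T:=\eta^{-C_1}.
\]
Let $\theta=\alpha\ep/16$. By Lemma~\ref{lem:vP}, w.o.p.\ the inequality $|v|\le\sqrt N\eta^{-\theta}$ implies $\|v\|_\infty\le\eta^{-2\theta}$. In that case Lemma~\ref{lem:char} gives
\[
\Phi(v)\le\exp(-c\eta^{8\theta/\alpha}|v|^2)\le\exp(-c\eta^{-\ep/2})<\eta^D.
\]
It remains to consider $|v|>\sqrt N\eta^{-\theta}$.

Define $\gamma$ by $T^{2\gamma}=\eta^{-\alpha\theta}$, and take $c_1$ from Lemma~\ref{lem:count}. Set $K=\eta^{-\ep_1}$, where $\ep_1>0$ is a small constant chosen last. Below, the exponent $C$ in $K^C$ never depends on $\ep_1$. Since $K\ge N^{c_0\ep_1}$, any fixed constant is less than $K$ for large $N$.

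\step{Step 2: A linear equation.}
Let $Z=Y/\sqrt N+\sqrt NE$, which is the matrix of the entries $\zeta_{ij}$ of the minor. By Lemma~\ref{lem:vP}, the space $\{v(P'):\deg P'<p\}$ has dimension $p$ w.o.p. Choose a basis forming the columns of a matrix $V$ with $V^*V=N\,\mathrm{Id}$, and denote the rows of $V$ by $V_j$. If $a$ is the coefficient of $y^{p-1}$ in $P'$, then
\[
Yv(P')=v(yP'-aQ)+ax,\qquad|a|\prec|v(P')|.
\]
Consequently there are a $p\times p$ matrix $\Lambda$ and a row $\ell$, with $|\ell|\prec1$, such that
\begin{equation}\label{eq:syl}
ZV=V\Lambda+x\ell.
\end{equation}
This equation and \eqref{eq:basic} give $\|\Lambda\|\prec\sqrt N$. Thus, w.o.p.,
\begin{equation}\label{eq:apriori}
\max|\zeta_{ij}|,\ \|x\|_\infty,\ \max_j|V_j|,\ |\ell|\le K,\qquad\|Z\|,\ \|\Lambda\|\le K\sqrt N.
\end{equation}
Write $v=V\omega_0$. We condition on $x$ and bound the probability that there exist $V,\Lambda,\ell,\omega_0$ satisfying $V^*V=N\,\mathrm{Id}$, \eqref{eq:syl}, \eqref{eq:apriori} and
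\begin{equation}\label{eq:bad}
\eta^{-\theta}\le|\omega_0|\le T,\qquad\Phi(V\omega_0)\ge\eta^D.
\end{equation}

\step{Step 3: Rounding and selection of rows.}
Round all real coordinates of $V,\Lambda,\ell,\omega_0$ to the grid of mesh $h=1/(K^2T\sqrt N)$, and denote the results by $V',\Lambda',\ell',\omega_0'$. By \eqref{eq:apriori},
\begin{equation}\label{eq:resid}
|ZV'-V'\Lambda'-x\ell'|\le CKNh=\frac{C\sqrt N}{KT}.
\end{equation}
We select four disjoint sets of row indices.

By the Cauchy--Binet formula, some $p$ rows of $V$ have a determinant of modulus at least one. The corresponding rows of $V'$ have least singular value at least $cK^{1-p}$. This exceeds $T^{-\gamma/(4d)}$ if $\ep_1$ is small. Start from these rows, and append further rows of $V'$ one at a time as long as one of them divides $\Ii$ by more than $K$. Call the resulting tuple $\bw_1$ and its index set $J_1$. Repeat the procedure outside $J_1$, starting from the empty tuple, to obtain $\bw_2$ and $J_2$. Set $\Ii_i=\Ii(\bw_i)$.

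A tuple of $n\ge1$ rows of $V'$ satisfies $c(K\sqrt n)^{-d}\le\Ii\le CT^d$. Hence $|J_1|$ and $|J_2|$ are bounded by a constant depending on $\ep_1$. For $j\notin J_1\cup J_2$ we have $V_j'\in W(\bw_i,K)$ for $i=1,2$. By the Lipschitz bound of Lemma~\ref{lem:count}, the whole grid cell centred at $V_j'$ lies in $W(\bw_i,2K)$.

If $K>N^{1/10}$, let $J_0=\emptyset$. Otherwise choose $J_0$ disjoint from $J_1\cup J_2$ such that
\begin{equation}\label{eq:J0}
|J_0|\le2N/K,\qquad\sum_{j\in J_0}(V_j')^*V_j'\ge\frac N{4K}\,\mathrm{Id}.
\end{equation}
To see that this is possible, keep each available index independently with probability $1/K$. The mean of the sum is at least $\frac N{2K}\mathrm{Id}$, and its standard deviation in Frobenius norm is $O(\sqrt{KN})=o(N/K)$.

Finally, let $J_3$ contain the remaining indices $j$ such that either $\phi(V_j\omega_0)<1/K$, or the $j$th row of the matrix in \eqref{eq:resid} has norm greater than $1/T$. By \eqref{eq:bad} and \eqref{eq:resid}, $|J_3|\le D/\ep_1+CN/K^2$. The set $J=J_0\cup J_1\cup J_2\cup J_3$ therefore has size $o(N)$, uniformly in $\eta$. We call the other indices \emph{free}.

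\step{Step 4: The probability of a free row.}
Fix $V',\Lambda',\ell'$ and the four sets. Condition on all entries of $Z$ except the $\zeta_{ij}=\bar\zeta_{ji}$ with $i$ free and $j\in J_0\cup J_1\cup J_2$. The free rows of $Z$ are then independent. Each of them must satisfy
\[
|S_0+S_{12}-y_i|\le1/T,\qquad S_0=\sum_{j\in J_0}\zeta_{ij}V_j',\quad S_{12}=\sum_{j\in J_1\cup J_2}\zeta_{ij}V_j',
\]
for a prescribed $y_i$, together with $|\zeta_{ij}|\le K$. These conditions force $|S_0-y_i|\le K^3$.

The last event has probability at most $K^CN^{-d/2}$. This is trivial if $K>N^{1/10}$. Otherwise it follows from \eqref{eq:esseen} with $R=K^{-3}$, Lemma~\ref{lem:char} and \eqref{eq:J0}. Given $S_0$, inequality \eqref{eq:esseen} and the Cauchy--Schwarz inequality bound the probability of the condition on $S_{12}$ by $CT^{-d}\sqrt{\Ii_1\Ii_2}$. Each free row thus meets its conditions with probability at most
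\begin{equation}\label{eq:rowprob}
K^CN^{-d/2}T^{-d}\sqrt{\Ii_1\Ii_2}=K^{C+2d}h^d\sqrt{\Ii_1\Ii_2}.
\end{equation}

\step{Step 5: The number of values of a free row.}
We claim that there is a set $W$, determined by $\bw_1,\bw_2,\omega_0'$, that contains the grid cells of all free rows of $V'$ and satisfies
\begin{equation}\label{eq:gain}
\vol(W)\sqrt{\Ii_1\Ii_2}\le K^CT^{-c_1/2}.
\end{equation}
We may assume that $2K\le T^{c_1}$. There are three cases.
\begin{enumerate}
\item[i)] If $\Ii_2\ge T^{c_1}\Ii_1$, take $W=W(\bw_2,2K)$ and apply Lemma~\ref{lem:count} 1).
\item[ii)] If $\Ii_2<T^{c_1}\Ii_1$ and $\Ii_1\ge T^\gamma$, take $W=W(\bw_1,2K)$ and apply Lemma~\ref{lem:count} 2).
\item[iii)] Otherwise $\sqrt{\Ii_1\Ii_2}\le T^{\gamma+c_1/2}$. Take $W=\{w:|w|\le3K,\ \phi(w\omega_0')\ge1/(2K)\}$.
\end{enumerate}
In the third case, a point $w$ in the cell of a free row $V_j'$ satisfies $|w\omega_0'-V_j\omega_0|\le C/K^2$, so it belongs to $W$. By \eqref{eq:phisq} and the H\"older property,
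\[
\vol W\le CK^2\int\EE e^{\ii\tilde\xi w\cdot\omega_0'}\,e^{-|w|^2/(2K^2)}\,\D w
\le CK^{2+d}\,\EE e^{-K^2\tilde\xi^2|\omega_0'|^2/2}\le K^C|\omega_0'|^{-\alpha}.
\]
By \eqref{eq:bad} this is at most $K^CT^{-2\gamma}$, after increasing $C$. Since $c_1\le\gamma$, the claim follows.

\step{Step 6: Union bound.}
There are at most $5^N\eta^{-C(|J|+1)}=\eta^{-o(N)}$ choices for the four sets, for $\Lambda',\ell',\omega_0'$ and for the rows $(V_j')_{j\in J}$. Given these, each free row of $V'$ has at most $h^{-d}\vol W$ possible values. By \eqref{eq:rowprob} and \eqref{eq:gain}, each free index contributes a factor $K^CT^{-c_1/2}$ to the union bound. Choose $\ep_1$ so small that this factor is at most $T^{-c_1/4}$. There are at least $N/2$ free indices, so the total probability is at most
\[
\eta^{-o(N)}T^{-c_1N/8}\le\eta^D
\]
for $N$ large. \qed

\section{Averaging over a block}\label{sec:block}

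Let $I=\{1,\dots,r\}$ be the union of two disjoint sets $I_1,I_2$. Let $\Bb$ be the real vector space of self-adjoint $r\times r$ matrices over $\FF$ that vanish on $I_1\times I_1$ and on $I_2\times I_2$. For an $r\times r$ matrix $B$, put
\[
M^B:=M+N\begin{pmatrix}B&0\\0&0\end{pmatrix}.
\]
This amounts to adding $B$ to a block of $H$. Fix a real, even Schwartz function $\chi$ on $\Bb$ whose Fourier transform equals one on the unit ball, and set $\chi_\tau=\tau^{-\dim\Bb}\chi(\cdot/\tau)$.

Fix $\ep>0$ and let $\delta=\eta^\ep$. Let $\Zz$ be a set of a fixed number of points with $|z|\le L_0$ and $\im z\ge\eta$. Assume that $\Zz$ is partitioned into clusters $\Zz_\cl$, and that the real parts of points in different clusters differ by at least $\delta$. For each cluster, let $\Xi_\cl(M)$ be a polynomial in the real and imaginary parts of the traces $\Tr(M-z)^{-1}$, $z\in\Zz_\cl$. We assume that its degree is bounded and that its coefficients have modulus at most $\eta^{-C}$.

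\begin{proposition}\label{prop:block}
Let $p=4|\Zz|$ and $\tau=\delta^{p+12}$. For every fixed $D$,
\[
\Big|\EE\prod_\cl\Xi_\cl(M)-\EE\prod_\cl\int_\Bb\Xi_\cl(M^B)\chi_\tau(B)\,\D B\Big|\le C\eta^D.
\]
\end{proposition}

\begin{remark}
Each cluster receives its own perturbation $B$. This will allow us to study eigenvalues near different energies separately.
\end{remark}

\begin{proof}
\step{Step 1: Reduction to finitely many variables.}
Consider the Schur complement
\[
F(z):=\frac{M_{II}-z}N-X^*(Y-z)^{-1}X.
\]
We have $\det(M^B-z)=N^r\det(Y-z)\det(F(z)+B)$. Taking logarithmic derivatives gives
\begin{equation}\label{eq:trace}
\Tr(M^B-z)^{-1}=\Tr(Y-z)^{-1}-\Tr\big[(F(z)+B)^{-1}F'(z)\big].
\end{equation}
For $B\in\Bb$ and $z\in\Zz$, the matrix $(F(z)+B)^{-1}=N\big((M^B-z)^{-1}\big)_{II}$ has norm at most $N/\eta$.

View $\mathbf F=(F(z),F'(z))_{z\in\Zz}$ as a point of a real vector space of fixed dimension $n_0$. For $\mathbf B=(B_\cl)$, let $\mathbf F+\iota\mathbf B$ be obtained by adding $B_\cl$ to $F(z)$ for each $z\in\Zz_\cl$. By \eqref{eq:trace}, $\prod_\cl\Xi_\cl(M^{B_\cl})$ is a function of $Y$ and $\mathbf F+\iota\mathbf B$.

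Multiply this function by smooth cutoffs, at a height $\eta^{-C}$, in the squared norm of its argument and in the squared norms of the inverses in \eqref{eq:trace}. We obtain a smooth function $\Gg$, depending on $Y$, such that
\[
\Gg(\mathbf F+\iota\mathbf B)=\prod_\cl\Xi_\cl(M^{B_\cl})\qquad\text{whenever }\max|\zeta_{ij}|\le1/\eta\text{ and }\max_\cl|B_\cl|\le1.
\]
Both sides are always bounded by $\eta^{-C}$. By \eqref{eq:basic} and the rapid decay of $\chi$, we may therefore use $\Gg$ in place of the product, at a cost $O(\eta^D)$.

The radius of the support of $\Gg$ and its derivatives up to order $n_0+1$ are bounded by $\eta^{-C}$, uniformly in $Y$. Thus $|\widehat\Gg(\Theta)|\le\eta^{-C}(1+|\Theta|)^{-n_0-1}$. By Fourier inversion, it remains to bound
\[
\eta^{-C}\int(1+|\Theta|)^{-n_0-1}\ \EE\big|\EE[e^{\ii\Theta\cdot\mathbf F}\,|\,Y]\big|\ \Big|1-\prod_\cl\widehat\chi\big(\tau(\iota^*\Theta)_\cl\big)\Big|\,\D\Theta.
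\]
The region $|\Theta|>\eta^{-C_0}$ contributes $O(\eta^D)$ if $C_0$ is large. The integrand vanishes if $|(\iota^*\Theta)_\cl|\le1/\tau$ for all $\cl$. It is therefore enough to show, for every fixed $D'$, that
\begin{equation}\label{eq:cf}
\EE\big|\EE[e^{\ii\Theta\cdot\mathbf F}\,|\,Y]\big|\le C\eta^{D'}
\quad\text{if }|\Theta|\le\eta^{-C_0}\text{ and }|(\iota^*\Theta)_\cl|>1/\tau\text{ for some }\cl.
\end{equation}

\step{Step 2: A rational function.}
Write $\Theta\cdot\mathbf F=\re\sum_z\Tr\big(\Theta_zF(z)+\Theta_z'F'(z)\big)$, and let $x_1,\dots,x_r$ be the columns of $X$. Up to a term that does not involve $X$, this phase equals
\[
-\re\sum_{i,j}x_i^*R_{ji}(Y)x_j,\qquad R(y):=\sum_{z\in\Zz}\Big(\frac{\Theta_z}{y-z}+\frac{\Theta_z'}{(y-z)^2}\Big).
\]
For $i\in I_1$ and $j\in I_2$, the part that involves both $x_i$ and $x_j$ is $-\re x_i^*b_{ij}(Y)x_j$. Here $b_{ij}$ is the rational function equal on $\RR$ to $R_{ji}+\overline{R_{ij}}$ if $\beta=2$, and to the real part of this function if $\beta=1$. We can write
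\[
b_{ij}=P_{ij}/Q,\qquad Q(y)=\prod_{z\in\Zz}(y-z)^2(y-\bar z)^2,
\]
where $P_{ij}\in\FF[y]$ has degree less than $p$ and $\|P_{ij}\|\le C|\Theta|$.

Let $\sigma_{ij}$ be the sum of the residues of $b_{ij}$ on $\Zz_\cl\cup\overline{\Zz_\cl}$, for the cluster $\cl$ in \eqref{eq:cf}. For $B\in\Bb$,
\[
(\iota^*\Theta)_\cl\cdot B=\re\sum_{z\in\Zz_\cl}\Tr(\Theta_zB)=\re\sum_{i\in I_1,\,j\in I_2}\sigma_{ij}B_{ij}.
\]
Hence $|\sigma_{ij}|\ge c/\tau$ for some pair $(i,j)$. Integrate $b_{ij}$ along the boundary of the $\delta/3$-neighbourhood of $\Zz_\cl\cup\overline{\Zz_\cl}$. On this contour $|Q|\ge(\delta/3)^p$, so $|\sigma_{ij}|\le C\delta^{-p}\|P_{ij}\|$. We conclude that $\|P_{ij}\|\ge\delta^{-1}=\eta^{-\ep}$.

\step{Step 3: Decoupling.}
Condition on everything except $x_i$ and $x_j$. The phase then has the form $f_1(x_i)+f_2(x_j)-\re x_i^*b_{ij}(Y)x_j$, with $f_1,f_2$ real. Let $x_j'$ be an independent copy of $x_j$. The Cauchy--Schwarz inequality gives
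\[
\big|\EE_{x_i,x_j}e^{\ii\Theta\cdot\mathbf F}\big|^2
\le\EE_{x_i}\big|\EE_{x_j}e^{\ii f_2(x_j)-\ii\re x_i^*b_{ij}(Y)x_j}\big|^2
\le\EE_{x_j,x_j'}\Phi\big(b_{ij}(Y)(x_j-x_j')\big).
\]
Taking expectations and applying Theorem~\ref{th:nonres} with exponent $2D'$ proves \eqref{eq:cf}.
\end{proof}

\section{Locally uniform universality}\label{sec:main}

\begin{theorem}\label{th:main}
Let $\beta\in\{1,2\}$ and let Assumption (Moments) hold.
\begin{enumerate}
\item[A)] Suppose that $\mu$ is H\"older, and fix $k\ge1$, $L>0$ and $\kappa\in(0,2)$. There are $c>0$ and $N_0$ such that, for $N\ge N_0$ and $|E|\le2-\kappa$, the measure $\rho^{(k)}_{N,E}$ has a continuous density on $[-L,L]^k$ and
\[
\sup_{s\in[-L,L]^k}\big|\rho^{(k)}_{N,E}(s)-\Upsilon_k(s)\big|\le N^{-c}.
\]
\item[B)] Suppose either that $\beta=1$ and $\nu=\mu$, or that $\mu$ has compact support and $\nu$ is a dilation of $\mu$. Then the following are equivalent:
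\begin{enumerate}
\item[i)] $\mu$ is H\"older;
\item[ii)] the locally uniform convergence \eqref{eq:goal} holds;
\item[iii)] for all large $N$, the measure $\EE\sum_j\delta_{\lambda_j(H)}$ has a bounded density on $[-1,1]$.
\end{enumerate}
\item[C)] Suppose that $\mu$ is H\"older. For $N$ large, uniformly in $|E|\le2-\kappa$ and in all $t\in(0,1]$,
\[
\PP\Big(\min_j|\lambda_j(H)-E|\le\frac t{N\varrho(E)}\Big)=2t\,\big(1+O(t+N^{-c})\big).
\]
\end{enumerate}
\end{theorem}

\begin{remark}
For $k=1$, part A) is a pointwise semicircle law, uniform on compact subsets of the bulk. For $E=0$, part C) gives the lower tail of the least singular value, with the sharp constant and no additive error.
\end{remark}

The proof needs one deterministic lemma, established in Appendix~\ref{app}. Let $\mathcal S_n$ be the space of self-adjoint $n\times n$ matrices over $\FF$. A \emph{$t$-bump} is a real $C^1$ function $\psi$ on $\mathcal S_n$, supported in a ball of radius $2t$ with arbitrary centre, such that $|\psi|+t|\nabla\psi|\le t^{-\dim\mathcal S_n}$.

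\begin{lemma}\label{lem:bump}
Let $1\le j\le n$ and let $\psi$ be a $t$-bump. The signed measure
\[
\int_{\mathcal S_n}\psi(A)\sum_{i_1,\dots,i_j\text{ distinct}}\delta_{(\lambda_{i_1}(A),\dots,\lambda_{i_j}(A))}\,\D A
\]
has a density bounded by $C_nt^{-j}$, with Lipschitz constant at most $C_nt^{-j-1}$.
\end{lemma}

\subsection{Proof of Theorem~\ref{th:main} A)}\label{sec:proofA}
We mollify the correlation measure at scale $\eta$ and show that the result barely changes when $\eta$ is doubled. It can then be identified at a polynomial scale by (Q2).

\step{Step 0: Constants.}
The Fr\'echet space of smooth functions supported in $[-L-2,L+2]^k$ is covered, by (Q2), by the closed, convex and symmetric sets
\[
\{f:\ \Delta_{N,E}(f)\le jN^{-1/j}\text{ for all }N\text{ and all }|E|\le2-\kappa\},\qquad j\ge1.
\]
By Baire's theorem one of them is a neighbourhood of zero. So there are $m_*\ge1$ and $c_*>0$ such that, on this space,
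\begin{equation}\label{eq:baire}
\Delta_{N,E}(f)\le C\|f\|_{C^{m_*}}N^{-c_*}.
\end{equation}
We fix, in this order,
\[
c_0=\frac{c_*}{4(k+m_*)},\qquad q=\lceil k/c_0\rceil+k+2,\qquad p=4kq,\qquad\ep=\frac1{2(k+1)(p+14)},
\]
and we set $\delta=\eta^\ep$, $\tau=\delta^{p+12}$ and $t=\delta^{p+14}$. These choices ensure that
\begin{equation}\label{eq:choices}
N^k\eta^{q-k}\le\eta,\qquad t^{-k-1}=\eta^{-1/2}.
\end{equation}

For $1\le l\le k$, let $\kk_l$ be the probability density proportional to $\prod_{j=1}^q(y^2+(lq+j)^2)^{-1}$. Put $\kk^\eta(y)=\prod_l\eta^{-1}\kk_l(y_l/\eta)$ for $y\in\RR^k$. Let $\lambda_j$ be the eigenvalues of $M$, and let $\tilde\rho$ be their $k$-point correlation measure, defined as in \eqref{eq:rho} without the factor $\varrho(E)$. In Steps 1 to 4 we prove that, for every fixed $L'$,
\begin{equation}\label{eq:cauchy}
\sup_{s\in[-L',L']^k}\big|\tilde\rho*\kk^\eta(s)-\tilde\rho*\kk^{2\eta}(s)\big|\le C\eta^{1/2},\qquad0<\eta\le N^{-c_0}.
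\end{equation}

\step{Step 1: Clusters and block averaging.}
Fix $s$ and let $\eta'\in\{\eta,2\eta\}$. Partition $\{1,\dots,k\}$ into clusters $\cl$, namely the connected components of the relation $|s_l-s_{l'}|\le\delta$. Choose $\bar s_\cl\in\{s_l:l\in\cl\}$. Define
\[
f_l(y)=\frac1{\eta'}\kk_l\Big(\frac{s_l-y}{\eta'}\Big),\qquad
\Xi_\cl(M)=\sum_{(j_l)_{l\in\cl}\text{ distinct}}\ \prod_{l\in\cl}f_l(\lambda_{j_l}).
\]
We have $f_l\le C/\eta$ everywhere, and
\begin{equation}\label{eq:tail}
f_l(y)\le C\eta^{q-1}\qquad\text{if }|y-s_l|\ge\delta/2,
\end{equation}
because $\delta/2\ge\eta^{1/2}$. If the same eigenvalue is used by two different clusters, then \eqref{eq:tail} applies to one of the factors. By \eqref{eq:choices},
\[
\tilde\rho*\kk^{\eta'}(s)=\EE\prod_\cl\Xi_\cl(M)+O(\eta).
\]

By inclusion and exclusion, $\Xi_\cl$ is a polynomial in the traces of products of distinct functions $f_l(M)$, $l\in\cl$. These products are real rational functions vanishing at infinity. Their poles $s_l\pm\ii(lq+j)\eta'$ are simple and at mutual distance at least $\eta$. Partial fractions show that Proposition~\ref{prop:block} applies, with $|\Zz|=kq$.

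Take $r_1$ from Lemma~\ref{lem:mass} with $D=q$, $L=L'$ and $C_*=k+1$, and let $|I_1|=|I_2|=r_1$. We obtain
\begin{equation}\label{eq:averaged}
\tilde\rho*\kk^{\eta'}(s)=\EE\prod_\cl\int_\Bb\Xi_\cl(M^B)\chi_\tau(B)\,\D B+O(\eta).
\end{equation}
By Lemmas~\ref{lem:crowd} and~\ref{lem:mass} and by \eqref{eq:basic}, there are a constant $n$ and an event $\mathcal E$ of probability at least $1-C\eta^q$ on which:
\begin{enumerate}
\item[(a)] every interval of length $\delta$ contains at most $n$ eigenvalues of $M$;
\item[(b)] every unit eigenvector satisfies $N|u_I|^2\le\delta^{-1}$;
\item[(c)] if $|w|=1$ and $|(M-\bar s_\cl)w|\le(k+1)\delta$ for some $\cl$, then $\sqrt N|w_{I_i}|\ge\delta$ for $i=1,2$.
\end{enumerate}
The product in \eqref{eq:averaged} is at most $C(N/\eta)^k$ in modulus, so $\mathcal E^c$ contributes $O(\eta)$. In the next two steps we fix a matrix in $\mathcal E$ and a cluster $\cl$, and write $\bar s=\bar s_\cl$.

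\step{Step 2: An effective matrix.}
By (a), there is a circle $\Gamma$ centred at $\bar s$, with radius in $[k\delta,(k+1)\delta]$, at distance at least $c\delta$ from the spectrum of $M$. It encloses a bounded number $n'$ of eigenvalues. Let $\Lambda$ be their diagonal matrix and $U$ the $N\times n'$ matrix of corresponding orthonormal eigenvectors.

Define $\mathsf Jw=\sqrt Nw_I$, so that $M^B=M+\mathsf J^*B\mathsf J$. Put $\Psi=\mathsf JU$ and $G(z)=(M-z)^{-1}$. By (a) and (b), $\|\Psi\|^2\le C/\delta$ and
\[
\|\mathsf JG(z)\mathsf J^*\|\le\delta^{-1}\sum_j|\lambda_j-z|^{-1}\le C\delta^{-2}\log N\le\delta^{-3},\qquad z\in\Gamma.
\]
Thus, for every complex matrix $B$ with $|B|\le\delta^4$, the matrix $M^B-z$ is invertible on $\Gamma$. By continuity, $M^B$ has exactly $n'$ eigenvalues inside $\Gamma$. Suppose for now that $n'\ge|\cl|$. The resolvent identity gives
\begin{equation}\label{eq:woodbury}
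U^*(M^B-z)^{-1}U=(\Lambda-z)^{-1}-(\Lambda-z)^{-1}\Psi^*B\big(1+\mathsf JG(z)\mathsf J^*B\big)^{-1}\Psi(\Lambda-z)^{-1}.
\end{equation}
Set
\[
S_i(B)=-\frac1{2\pi\ii}\oint_\Gamma(z-\bar s)^i\,U^*(M^B-z)^{-1}U\,\D z\quad(i=0,1),\qquad
\Kk(B)=\bar s+S_0^{-1/2}S_1S_0^{-1/2}.
\]
By \eqref{eq:woodbury}, $S_0(0)=1$ and $\|S_i(B)-S_i(0)\|\le C\delta^2$. Hence $\Kk$ is holomorphic and bounded by $C$ on $\{|B|<\delta^4\}$.

For $B\in\Bb$, let $\Pi^B$ be the spectral projection of $M^B$ for the interior of $\Gamma$. The columns of $\Pi^BUS_0^{-1/2}$ form an orthonormal basis of its range, and $\Kk(B)\in\mathcal S_{n'}$ is the matrix of $M^B$ in this basis. So the eigenvalues of $\Kk(B)$ are exactly those of $M^B$ inside $\Gamma$.

A residue computation in \eqref{eq:woodbury} shows that the differentials of $S_0$ and $S_1$ at zero are $0$ and $B\mapsto\Psi^*B\Psi$, respectively. With Cauchy's estimates, this yields
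\begin{equation}\label{eq:Kder}
D\Kk(0)B=\Psi^*B\Psi,\qquad\|D^2\Kk(B)\|\le C\delta^{-8}\quad\text{for }|B|\le\delta^4/2.
\end{equation}
By (c), the blocks $\Psi_1,\Psi_2$ of $\Psi$ corresponding to $I_1,I_2$ have left inverses $\Psi_i^+$ of norm at most $1/\delta$. Define $\Ll:\mathcal S_{n'}\to\Bb$ by
\[
\Ll A=\frac12\begin{pmatrix}0&(\Psi_1^+)^*A\Psi_2^+\\(\Psi_2^+)^*A\Psi_1^+&0\end{pmatrix}.
\]
Then $\Psi^*(\Ll A)\Psi=A$ and $|\Ll A|\le\delta^{-2}|A|$.

\step{Step 3: The averaged law of the effective matrix.}
Let $\vartheta_t$ be the dilation to scale $t$ of a smooth probability density with compact support in the open unit ball of $\mathcal S_{n'}$. Translation invariance of Lebesgue measure gives
\begin{equation}\label{eq:split}
\int\Xi_\cl(M^B)\chi_\tau(B)\,\D B=\iint\Xi_\cl(M^{B+\Ll A})\,\chi_\tau(B+\Ll A)\vartheta_t(A)\,\D A\,\D B.
\end{equation}
Since $t\delta^{-2}=\tau$, the function $A\mapsto\chi_\tau(B+\Ll A)\vartheta_t(A)$ equals $\mathsf w(B)$ times a $t$-bump, with a weight satisfying
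\[
0\le\mathsf w(B)\le C_a\,\tau^{-\dim\Bb}(1+|B|/\tau)^{-a}\qquad\text{for every }a>0.
\]
In particular $\int\mathsf w\le C$. As $\delta^{11}/\tau\ge1/\delta$, the region $|B|>\delta^{11}$ contributes $O(\eta)$ to \eqref{eq:split}.

For $|B|\le\delta^{11}$, consider the map $A\mapsto\Kk(B+\Ll A)$ on $\{|A|<t\}$. By \eqref{eq:Kder}, its differential is within $C\delta$ of the identity, and its second differential is bounded by $C\delta^{-12}\le1/t$. It is therefore a diffeomorphism onto a subset of a ball of radius $2t$. It pushes the above density forward to $C\mathsf w(B)$ times a $t$-bump.

Apply Lemma~\ref{lem:bump} with $j=|\cl|$ and integrate over $|B|\le\delta^{11}$. The averaged $|\cl|$-point correlation measure of the eigenvalues inside $\Gamma$ then has a density $g_\cl$ such that
\[
\|g_\cl\|_\infty\le Ct^{-|\cl|},\qquad\mathrm{Lip}(g_\cl)\le Ct^{-|\cl|-1}.
\]
This function does not depend on the choice of $\eta'$. Eigenvalues outside $\Gamma$ lie at distance at least $\delta$ from each $s_l$, $l\in\cl$, so they contribute $O(\eta)$ by \eqref{eq:tail}. The kernels $\kk_l$ have finite first moments, and we conclude that
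\begin{equation}\label{eq:onecluster}
\int\Xi_\cl(M^B)\chi_\tau(B)\,\D B=g_\cl\big((s_l)_{l\in\cl}\big)+O\big(\eta t^{-|\cl|-1}\big).
\end{equation}
If $n'<|\cl|$, then for $|B|\le\delta^4$ every term of $\Xi_\cl(M^B)$ uses an eigenvalue outside $\Gamma$. In that case \eqref{eq:onecluster} holds with $g_\cl=0$.

\step{Step 4: Comparison of two scales.}
Multiply \eqref{eq:onecluster} over the clusters, using $\eta\le t$. On $\mathcal E$, the products in \eqref{eq:averaged} for $\eta'=\eta$ and for $\eta'=2\eta$ differ by $O(\eta t^{-k-1})=O(\eta^{1/2})$. This proves \eqref{eq:cauchy}.

\step{Step 5: Conclusion.}
Write $\rho=\rho^{(k)}_{N,E}$ and $\eta_0=N^{-2c_0}$. The measure $\rho$ is a dilation of $\tilde\rho$ by the factor $\varrho(E)$, which is bounded above and below. Hence \eqref{eq:cauchy} also holds for $\rho$, for all $\eta\le\eta_0$.

The continuous functions $\rho*\kk^{2^{-j}\eta_0}$ therefore converge uniformly on $[-L-1,L+1]^k$ as $j\to\infty$. They also converge weakly to $\rho$. So $\rho$ has a continuous density in the interior of this cube, and
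\[
\sup_{[-L,L]^k}|\rho-\rho*\kk^{\eta_0}|\le C\eta_0^{1/2}.
\]

Let $s\in[-L,L]^k$. Multiply $\kk^{\eta_0}(s-\cdot)$ by a fixed smooth cutoff that equals one on $[-L-1,L+1]^k$ and is supported in $[-L-2,L+2]^k$. Since $\rho$ has mass at most $N^k$ and $\Upsilon_k$ is bounded, this changes the integrals against them by $O(N^k\eta_0^{2q-k}+\eta_0)=O(\eta_0)$. The resulting test function has $C^{m_*}$ norm at most $C\eta_0^{-k-m_*}=CN^{c_*/2}$. By \eqref{eq:baire},
\[
|\rho*\kk^{\eta_0}(s)-\Upsilon_k*\kk^{\eta_0}(s)|\le CN^{-c_*/2}+C\eta_0.
\]
Finally, $|\Upsilon_k*\kk^{\eta_0}-\Upsilon_k|\le C\eta_0$ because $\Upsilon_k$ is Lipschitz. This proves A) for any $c<c_0$. \qed

\subsection{Proof of Theorem~\ref{th:main} B)}
Part A) shows that i) implies ii), and ii) with $k=1$ implies iii). Assume iii) and fix a large $N$. The matrix $H$ is a linear function of at most $N^2$ independent variables of law $\mu$. If all of them lie in $[x-t,x+t]$, then
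\[
\|H-xN^{-1/2}A_N\|\le C_Nt.
\]
Here $A_N$ is the self-adjoint matrix with a fixed constant on the diagonal, and with all entries above the diagonal equal to $1$ if $\beta=1$ and to $(1+\ii)/\sqrt2$ if $\beta=2$.

If $\beta=1$ and $\nu=\mu$, then $A_N$ has rank one, so zero is an eigenvalue. In general, $A_N(e_1-e_2)$ has at most two nonzero coordinates, so $A_N$ has an eigenvalue bounded independently of $N$. Under either hypothesis of B), the matrix $xN^{-1/2}A_N$ therefore has an eigenvalue $E_x\in[-\frac12,\frac12]$ for every $x$ in the support of $\mu$. By Weyl's inequality and iii), for all such $x$ and all small $t$,
\[
\mu([x-t,x+t])^{N^2}\le\EE\,\#\{j:\ |\lambda_j(H)-E_x|\le C_Nt\}\le C_N't.
\]
This gives \eqref{eq:holder} with $\alpha=N^{-2}$. \qed

\subsection{Proof of Theorem~\ref{th:main} C)}
Let $\mathcal N$ be the number of eigenvalues in the interval in question. Part A) with $k=1,2$ gives $\EE\mathcal N=2t(1+O(N^{-c}))$ and $\EE\mathcal N(\mathcal N-1)\le Ct^2$. The claim follows from $\mathcal N-\mathcal N(\mathcal N-1)\le\one_{\mathcal N\ge1}\le\mathcal N$. \qed

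\appendix
\section{Technical proofs}\label{app}

\subsection{Proof of Lemma~\ref{lem:char}}
1) It suffices to bound $\EE(1-\cos u\tilde\xi)$ from below for $u\in\RR$. It is at least $cu^2$ for $|u|\le1$, since $\tilde\xi$ has finite variance and no atoms.

For $|u|\ge1$, fix $R$ with $\PP(|\tilde\xi|\le R)\ge3/4$. The set $\{y:|y|\le R,\ \mathrm{dist}(uy,2\pi\mathbb Z)\le t\}$, with $t\le1$, is covered by $C|u|$ intervals of radius $t$. Its probability is at most $C|u|t^\alpha$, which is less than $1/4$ for $t=c|u|^{-1/\alpha}$. Hence $\EE(1-\cos u\tilde\xi)\ge c|u|^{-2/\alpha}$. Since $2+2/\alpha\le4/\alpha$, the claim follows.

2) Restrict the law of $\tilde\xi$ to $\pm[2^j,2^{j+1})$, where $j\in\mathbb Z$, and rescale it to $[1,2]$ without normalising. The resulting measure gives an interval of radius $t$ mass at most
\[
C\min\big((2^jt)^\alpha,\,1,\,2^{-2j}\big)\le Ct^{\alpha/2},
\]
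uniformly in $j$. Take $m$ and $a'$ from (Q4) with $a=\alpha/2$.

For $|u|$ large, discard the pieces with $2^{|j|}>|u|^{1/(2m)}$, which have total mass at most $C|u|^{-\alpha/(2m)}$. There remain $O(\log^m|u|)$ products of pieces. In each of them the rescaled frequency is at least $|u|^{1/2}$ in modulus, so (Q4) bounds its contribution by $C|u|^{-a'/2}$. \qed

\subsection{Proof of Lemma~\ref{lem:crowd}}
Fix an interval $J$ of length $2\delta$ and suppose that it contains more than $n$ eigenvalues of $M$. Take a unit eigenvector $u$ with eigenvalue $\lambda\in J$, and an index $i$ with $|u_i|\ge N^{-1/2}$. Use \eqref{eq:blocks} with $I=\{i\}$, and let $u'$ be the remaining part of $u$. Then $(Y-\lambda)u'=-\sqrt Nu_iX$.

By interlacing, the projection $\Pi=\one_J(Y)$ has rank at least $n$. Moreover $|\Pi X|\le|\Pi(Y-\lambda)u'|\le2\delta$. By \eqref{eq:sb} and a union bound over $i$, the probability of the event is at most $N(C\delta^\alpha)^n$.

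The spectrum lies in $[-N/\eta,N/\eta]$ w.o.p., so $O(N\eta^{-1-\ep})$ intervals $J$ suffice. It remains to take $n$ large in terms of $\alpha,\ep,D,c_0$. The same proof applies to a minor. \qed

\subsection{Proof of Lemma~\ref{lem:mass}}
Use the decomposition \eqref{eq:blocks} and put $\delta_1=\delta^{1/4}$. By Lemma~\ref{lem:crowd}, outside an event of probability $\eta^{D+1}$, every interval of length $2\delta_1$ contains at most $n$ eigenvalues of $Y$. The number $n$ does not depend on $r_1$, and we work outside this event. Let
\[
\Pi=\one_{[s-\delta_1,s+\delta_1]}(Y),\qquad R=(1-\Pi)(Y-s)^{-1}.
\]
Then $\Pi$ has rank at most $n$. The Frobenius norm of $R$ is at most $C/\delta_1$, and its trace norm is at most $C\delta_1^{-1}\log N$. By Rosenthal's inequality, an orthonormal eigenbasis $(u_j)$ of $Y$ satisfies $\max_j|X^*u_j|\prec1$. Therefore
\[
\|\Pi X\|\prec1,\qquad\|RX\|+\|X^*RX\|\prec1/\delta_1.
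\]

Suppose that $w=(w_I,w')$ is a unit vector such that $e=(M-s)w$ and $\psi=\sqrt Nw_I$ satisfy $|e|\le C_*\delta$ and $|\psi|<\delta$. Write $e=(e_I,e')$. The two block equations give
\[
(1-\Pi)w'=R(e'-X\psi),\qquad X^*w'=N^{-1/2}e_I-N^{-1}(M_{II}-s)\psi.
\]
Hence $|(1-\Pi)w'|+|X^*(1-\Pi)w'|+|X^*w'|\prec\delta^{3/4}$. Apart from a negligible event, it follows that $|\Pi w'|\ge1/2$ and that the range of $\Pi$ contains a unit vector $y$ with $|X^*y|\le\delta^{1/2}$.

Given $Y$, choose a $\delta$-net of the unit sphere of this range with at most $(3/\delta)^{2n}$ points. One of its points satisfies $|X^*y_0|\le2\delta^{1/2}$. By \eqref{eq:sb} and the independence of the columns of $X$, this has probability at most $(3/\delta)^{2n}(C\delta^{\alpha/2})^{r_1}$. For $r_1$ large, this is at most $\eta^{D+1}$. \qed

\subsection{Proof of Lemma~\ref{lem:vP}}
Fix $\ep,D$, let $\delta=\eta^\ep$, and fix $n_1>(D+1)/(\alpha\ep)$. By \eqref{eq:window} and Lemma~\ref{lem:crowd}, with probability $1-O(\eta^D)$ we can select $p$ groups of $n_1$ eigenvalues of $Y$ in $[-1/\delta,1/\delta]$, at mutual distance greater than $\delta$. By \eqref{eq:sb}, with probability $1-O(\eta^D)$ the projection of $x$ onto each of the $p$ corresponding subspaces has norm at least $\delta$.

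A nonzero $P$ has at most $p-1$ roots. One of the groups therefore lies at distance at least $\delta/2$ from all of them. For $y$ in this group and every root $z$, we have $|y-z|\ge c\delta^2(1+|z|)$, as one sees by separating $|z|\le2/\delta$ from $|z|>2/\delta$. Thus $|P(y)|\ge c\delta^{2p}\|P\|$, while $|Q(y)|\le C\delta^{-p}$. It follows that $|v(P)|\ge c\delta^{3p+1}\|P\|$ for all $P$. Since $\ep$ and $D$ are arbitrary, the first bound is proved.

For the second, let $\Pi=\one_{[-2L_0,2L_0]}(Y)$. Its rank is $\prec1$ by Lemma~\ref{lem:crowd}, so \eqref{eq:basic} gives $\sqrt N\|\Pi v(P)\|_\infty\prec|v(P)|$.

For $0\le i<p$, put $B_i=(1-\Pi)Y^iQ(Y)^{-1}$. Since $|y^i/Q(y)|\le C/|y|$ for $|y|>2L_0$, Lemma~\ref{lem:crowd} gives $|B_i|\prec1$. By \eqref{eq:basic}, each row of $B_i$ has norm $\prec N^{-1/2}$, and Rosenthal's inequality yields $\|B_ix\|_\infty\prec N^{-1/2}$. Consequently $\sqrt N\|(1-\Pi)v(P)\|_\infty\prec\|P\|\prec|v(P)|$. \qed

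\subsection{Proof of Lemma~\ref{lem:bump}}
By scaling we may take $t=1$. Let $\mathsf V(\lambda)=\prod_{i<i'}(\lambda_i-\lambda_{i'})^\beta$, and identify $\lambda\in\RR^n$ with a diagonal matrix. By Weyl's integration formula, the density for $j=n$ is
\[
f(\lambda)=c_n|\mathsf V(\lambda)|\int\psi(O\lambda O^*)\,\D O,
\]
where $\D O$ is Haar measure on the orthogonal or unitary group.

Let $A_0$ be the centre of the supporting ball, and let $\mathsf h(\lambda)$ be the Haar measure of the set of $O$ with $|O\lambda O^*-A_0|\le2$. The function $f$ is locally Lipschitz. Since all norms on polynomials of bounded degree are equivalent, we have almost everywhere
\[
|f|+|\nabla f|\le C\,\mathsf h(\lambda)\big(|\mathsf V(\lambda)|+|\nabla\mathsf V(\lambda)|\big)
\le C\,\mathsf h(\lambda)\int_{|\lambda'-\lambda|\le1}|\mathsf V(\lambda')|\,\D\lambda'.
\]
If $|O\lambda O^*-A_0|\le2$ and $|\lambda'-\lambda|\le1$, then $|O\lambda'O^*-A_0|\le3$. By Weyl's formula again, the right-hand side is at most $C$ times the volume of a ball of radius $3$ in $\mathcal S_n$. This bound does not depend on $A_0$.

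By the Hoffman--Wielandt inequality, $f$ is supported in at most $n!$ balls of radius $2$. Integrating out $n-j$ variables completes the proof. \qed

\end{document}
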